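\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\pr}{\mathsf p}
\newcommand{\Cat}{\mathrm{Cat}}

\title{A R\'emy algorithm for the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Independent uniform points of the Brownian tree span a uniform binary tree, and adding the points one at a time is R\'emy's algorithm. We prove an analogue for the Brownian sphere. From $n$ independent uniform points of the sphere and some coin flips, we build a planar triangulation with edge lengths which, given its size, is \emph{exactly} uniform. Adding a point changes a bounded expected number of edges, and the weighted triangulations converge almost surely, in the Gromov--Hausdorff--Prokhorov topology, to the sphere from which the points were drawn.

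The construction rests on a new correspondence between real-labelled binary trees and weighted triangulations, in which a sweep through the level sets of the labels is read as a peeling exploration.
\end{abstract}

\section{Introduction}

We first describe our sequence of growing triangulations and state the results. The method and the literature are discussed afterwards.

\subsection{The triangulation spanned by points of the Brownian sphere}

R\'emy's algorithm \cite{Re} produces a uniform binary tree at every step, each step is a local modification, and the rescaled trees converge almost surely to the Brownian tree \cite{CH}. These facts have a common explanation: the $n$-th tree is spanned by $n$ independent uniform points of the limit \cite{Al}. S\'enizergues \cite{Se} extended the almost sure convergence to a large class of growing graphs, whose limits consist of blocks glued along a tree. We show that the whole picture also exists for the Brownian sphere, the universal scaling limit of random planar maps \cite{LG13,Mi}.

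Let $\cT$ be the Brownian tree coded by a normalised excursion $\mathbf e$, and let $\pr:[0,1]\to\cT$ be the projection. Let $Z$ be Brownian motion indexed by $\cT$. The Brownian sphere $(\cS,D,\mu)$ is a quotient of $\cT$ defined from $Z$, see Section~\ref{s:recall}. Conversely, $(\mathbf e,Z)$ is determined by the sphere, two marked points and an orientation \cite{AJKM}.

Let $U_1,U_2,\dots$ be uniform on $[0,1]$, independent of each other and of $(\mathbf e,Z)$. For $n\ge2$, the points $\pr(U_1),\dots,\pr(U_n)$ span a plane binary tree $\tau_n$, rooted at their last common ancestor. The \emph{bottom} of an edge of $\tau_n$ is the point of that edge where $Z$ is smallest. We record the values of $Z$ at the branch points and at the bottoms. We also toss a fair coin for each bottom, once and for all.

In Section~\ref{s:sweep} we turn these data, by a deterministic rule, into a planar map $\Delta_n$ with positive edge lengths. This map is a triangulation of the $1$-gon, with loops and multiple edges allowed. We write $\bT_V$ for the set of such maps with $V$ vertices. For $V\ge3$ it is in bijection with the rooted triangulations of the sphere with $V$ vertices. Let $V_n$ be the number of vertices of $\Delta_n$.

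\begin{theorem}\label{t:law}
For every $n\ge2$, conditionally on $V_n=V$, the map $\Delta_n$ is uniform on $\bT_V$. Given the map, the edge lengths divided by their sum are uniform on the simplex. Moreover $\E[V_n]=\frac23(n+1)$, and $V_n/n\to\frac23$ almost surely.
\end{theorem}

The faces of $\Delta_n$ are indexed by bottoms, so every face $f$ has a position $x_f\in\cS$. The sides of each triangle come in a specified order. We say that $\Delta_n$ and $\Delta_{n+1}$ \emph{share} an edge if the same two sides of the same faces are glued in both maps, with the same length.

\begin{theorem}\label{t:local}
The expected number of edges of $\Delta_n$ or $\Delta_{n+1}$ that are not shared is bounded uniformly in $n$. Almost surely, for all large $n$, every face of $\Delta_n$ is a face of $\Delta_{n+1}$.
\end{theorem}

For two faces $f,g$ of $\Delta_n$, let $d_n(f,g)$ be the least total length of the edges crossed by a dual path from $f$ to $g$.

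\begin{theorem}\label{t:conv}
Almost surely,
\begin{equation}\label{e:main}
\max_{f,g}\big|d_n(f,g)-D(x_f,x_g)\big|\underset{n\to\infty}{\longrightarrow}0,
\end{equation}
and the empirical measure of the points $x_f$ converges weakly to $\mu$. In particular the set of faces of $\Delta_n$, with the distance $d_n$ and the uniform measure, converges almost surely to $(\cS,D,\mu)$ in the Gromov--Hausdorff--Prokhorov topology.

The set of vertices of $\Delta_n$, with the uniform measure and the graph distance multiplied by $(9/(2n))^{1/4}$, converges in probability to the same space.
\end{theorem}

\paragraph{A line-breaking construction.}
One does not need the sphere in order to run the algorithm. The subtrees of $\cT$ spanned by its root and the successive points are given by Aldous' line-breaking construction \cite{Al}. It is enough to graft each new segment on a uniformly chosen side, and to run a Brownian motion along it. The shapes of the trees $\tau_n$ then follow R\'emy's algorithm, and $\Delta_n$ is read from $\tau_n$.

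\subsection{Triangles glued along a labelled tree}

Let a level $r$ rise, and consider the connected components of the part of a labelled tree that lies above $r$. A component can gain a boundary point, split in two, or disappear. These are also the three possible outcomes when one peels a side of a triangulated polygon: a new vertex appears, the polygon splits, or an empty $2$-gon is closed.

The two descriptions match exactly if the boundary point in the direction of the root is \emph{not} counted as a corner of the polygon. One side of the polygon then corresponds to two arcs of the component, and is peeled at twice the rate of the others. The law of a uniform triangulation is insensitive to the order of peeling, and this gives Theorem~\ref{t:law}.

Each edge of the triangulation is determined by few leaves of the tree. Together with the exchangeability of the points, this gives Theorem~\ref{t:local}. It also gives a maximal inequality, which turns estimates at a fixed $n$ into almost sure convergence.

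\subsection{Scope of the results and earlier work}

\paragraph{Growth procedures.}
Marchal \cite{Ma} obtained from R\'emy's algorithm a sequence of random walks that converges almost surely to Brownian motion. For planar maps, Bettinelli \cite{Be} grows uniform quadrangulations by cutting and sliding along paths. Addario-Berry \cite{AB} and Caraceni and Stauffer \cite{CS} transfer the leaf-by-leaf growth of trees to maps, and Fleurat \cite{Fl} uses such couplings to prove convergence in distribution. Other dynamics on Brownian trees appear in \cite{CM,CCFT}. We know of no earlier local growth procedure for uniform maps whose rescaled trajectory is proved to converge, even in probability.

\paragraph{Discretisations of the sphere.}
Poisson--Voronoi tessellations of Brownian surfaces \cite{GMS} are also built from sampled points, but are not known to produce uniform maps. The same growth-fragmentation describes the scaling limit of the branching peeling of triangulations \cite{BCK} and the level sets of $Z$ \cite{LR}. Theorem~\ref{t:law} can be seen as an identity at finite size behind this coincidence.

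\paragraph{Borrowed ideas.}
Peeling comes from Tutte's decomposition and from Angel \cite{An}. Its link with exponential lengths on the dual map is studied in \cite{AmB,CL}. Our lower bound on distances is a quantitative form of Le Gall's re-rooting argument \cite{LG13}, and relies on an estimate of Miermont \cite{Mi}. Counting the changes caused by the last point through exchangeability is the backward analysis of computational geometry, see \cite{ClS}.

\paragraph{What is not proved.}
The size $V_n$ is random, and a step may add no vertex or several. Almost sure convergence is proved for $d_n$. For the graph distance we prove only convergence in probability, because we use the comparison of distances from \cite{CL}.

\subsection{Organisation of the paper}

Section~\ref{s:sweep} is deterministic and contains the construction. Section~\ref{s:recall} collects the published results that we use. Section~\ref{s:law} computes the law of $\Delta_n$, and Section~\ref{s:app} studies the sequence $(\Delta_n)$. Two technical estimates are proved in the appendix.

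Constants $c,C>0$ may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$.

\section{Gluing triangles along a labelled tree}\label{s:sweep}

\subsection{Labelled trees}

Consider a rooted plane tree with $n\ge2$ leaves in which all other vertices, called \emph{nodes}, have two children. We make it a \emph{labelled tree} $\tau$ by giving each node $u$ a real label $z(u)$, and each edge $e$ a real label $m(e)$ and a \emph{sign}, left or right. We require that $m(e)<z(u)$ whenever the node $u$ is an end of $e$. Labels are distinct, and are considered up to a common additive constant.

We view $\tau$ as a topological tree. An edge is \emph{inner} if both its ends are nodes. The \emph{bottom} of $e$ is its midpoint if $e$ is inner, and its leaf otherwise. We give the bottom the label $m(e)$ and interpolate linearly. The \emph{contour} is the closed tour around $\tau$. It visits the bottom of a leaf edge once. It visits the bottom of an inner edge twice, once on each side, and the sign selects one of these two visits.

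The tree $\tau_n$ of the introduction is a labelled tree, with labels given by $Z$ and signs given by the coins.

\paragraph{Pruning.}
An edge is \emph{terminal} if its label is smaller than that of every edge descending from it. In particular leaf edges are terminal. Let $\tau^\circ$ be obtained by deleting all descendants of terminal edges. A tree is \emph{reduced} if none of its inner edges is terminal. The tree $\tau^\circ$ is reduced, because the lowest descendant in $\tau$ of an inner edge of $\tau^\circ$ is not deleted.

\paragraph{Clusters.}
Fix a level $r$ that is not the label of a node or of an edge. A \emph{cluster} is a connected component of the set of points with label larger than $r$. If a cluster does not contain the root, one of its boundary points separates it from the root, and we call this point its \emph{stem}. All other boundary points are \emph{feet}. A \emph{gap} is a maximal arc of the contour on which the label exceeds $r$. Around a cluster, gaps and boundary points alternate.

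\subsection{The sweep}

We let $r$ increase. Each cluster with $p\ge1$ feet carries a $p$-gon that remains to be filled with triangles. Its corners correspond to the feet, in cyclic order. A side is \emph{represented} by the gaps between the two corresponding feet. There are two such gaps if the stem lies between these feet, and the side is then called \emph{double}. Otherwise there is one, and the side is \emph{simple}. A cluster with no foot carries nothing.

The polygons evolve by the following rules. In the first three, $r$ crosses $m(e)$, and we consider the cluster that contains the bottom of $e$ just before.
\begin{enumerate}[label=(R\arabic*)]
\item \emph{The edge $e$ is terminal and the cluster has no foot.} A first foot appears. Create a face $f(e)$ of degree one. Its boundary is the new $1$-gon.
\item \emph{The edge $e$ is terminal and the cluster has a foot.} A new foot appears in some gap $G$. Glue a triangle $f(e)$ on the side represented by $G$. Its third corner is a new vertex, which corresponds to the new foot.
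\item \emph{The edge $e$ is not terminal.} Let $G$ be the gap containing the selected visit of the bottom of $e$, and $G'$ the gap containing the other visit. Going from the selected visit to the other one around the descendants of $e$, we meet $j\ge1$ feet. Glue a triangle $f(e)$ on the side represented by $G$, with its third corner at the last of these feet.

The cluster splits in two, and so does the polygon. The cluster that descends from $e$ receives the $j$-gon whose corners are these $j$ feet. Its new side is double. The other cluster receives the remaining $(p+1-j)$-gon, in which the third corner of $f(e)$ now corresponds to the new foot on $e$.
\item \emph{The level crosses $z(u)$.} The cluster of $u$, which has two feet, disappears. Close its $2$-gon by gluing the two sides together.
\end{enumerate}
In (R2) and (R3), the side represented by $G$ is the \emph{base} of $f(e)$. In (R1) and (R2), if $e$ is inner, its descendants form a separate cluster with a stem and no foot.

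Rules (R2)--(R4) are the cases of Tutte's decomposition. Indeed, behind a given side of a triangulated $p$-gon there is either a triangle with a new vertex, or a triangle whose third corner is one of the $p$ corners, or nothing if the polygon is an empty $2$-gon. The sweep therefore produces a family $\widehat\Delta(\tau)$ of triangulations of the $1$-gon, one for each use of (R1).

We call $\Delta(\tau)$ the first of them. It depends only on $\tau^\circ$. Its faces are the $f(e)$ for $e\in\tau^\circ$, and its vertices correspond to the leaves of $\tau^\circ$. Each of the other triangulations has its faces indexed by descendants of one terminal edge. We set $\Delta_n=\Delta(\tau_n)$.

\paragraph{Lengths.}
As $r$ increases, each gap adds length at unit speed to the side that it represents. The length $\ell(a)$ of an edge $a$ is the total that it receives. In (R4), the contributions of the two sides are added. We write $d$ for the resulting distance between faces of $\Delta(\tau)$. Multiplying the labels by a positive constant multiplies the lengths by that constant and leaves the map unchanged.

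\paragraph{The life of a side.}
A side is created by a face, and lives until it is used as a base or closed. It stays simple, or stays double, throughout its life. Its gaps only shrink. The edges of $\tau$ on which they end change only when one of them is the gap $G'$ of (R3). In that case, unless it is also the base, the side keeps the part of $G'$ that does not descend from the bottom of $e$. We then say that $e$ \emph{trims} the side. An edge trims at most one side, and its triangle has a corner at an end of that side.

\subsection{Distances}

For $e\in\tau^\circ$ let $\bar f(e)=f(e)$. For any other edge let $\bar f(e)=f(b)$, where $b$ is the leaf edge of $\tau^\circ$ from which $e$ descends. We use three parameters:
\begin{itemize}
\item $A$ is the largest of the lengths in $\Delta(\tau)$ and of the differences $z(u)-m(e)$ with $u$ an end of $e$;
\item $H$ is the largest vertex degree in $\Delta(\tau)$;
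\item $K$ is the maximum, over all visits $v$ of a bottom, of the number of edges that carry, at some level, a stem which is an end of the gap containing $v$.
\end{itemize}

\begin{lemma}\label{l:dist}
For $e,e'\in\tau^\circ$ we have $d(f(e),f(e'))\ge|m(e)-m(e')|$. For any edges $e,e'$ of $\tau$, and any arc of the contour joining their bottoms, with smallest label $r_0$,
\[
d(\bar f(e),\bar f(e'))\le m(e)+m(e')-2r_0+2(K+1)(H+2)A.
\]
\end{lemma}

\begin{proof}
An edge between $f(e)$ and $f(e')$ receives length at speed at least one between the levels $m(e)$ and $m(e')$. This proves the lower bound.

For the upper bound we may assume that $e,e'\in\tau^\circ$. Indeed, if $\bar f(e)\neq\bar f(e')$, the arc passes through the bottoms of the edges that index these faces, and their labels are at most $m(e)$ and $m(e')$.

View the dual map as a metric graph. The \emph{front} of a side is the point of its dual edge reached by travelling, from the face that created the side, the length that the side has received so far. Let $v$ be the visit of the bottom of $e$ at which the arc starts. For $r$ between the smallest label of $\tau$ and $m(e)$, let $y_r$ be the front of the side represented by the gap containing $v$.

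The point $y_r$ moves at speed one, except when this gap ends on a stem, in which case its speed is two. This happens for a set of levels of measure at most $KA$. When the side is used as a base, $y_r$ reaches the new face, and the gap of $v$ then represents a side created by that face. So $y_r$ is continuous at such a level.

The point $y_r$ can jump only when an edge $b$ trims the side and $v$ lies in the part that descends from $b$. The new gap of $v$ then ends on the stem carried by $b$, so there are at most $K$ jumps. Each has length at most $(H+1)A$, since one can turn around the vertex common to $f(b)$ and the trimmed side. For the same reason, the limit of $y_r$ as $r\uparrow m(e)$ is within $(H+1)A$ of $f(e)$. Hence
\[
d(y_r,f(e))\le m(e)-r+(K+1)(H+2)A.
\]
The same bound holds at the other end of the arc. Just below $r_0$, the two ends lie in the same gap and define the same front. If $r_0$ is the smallest label of $\tau$, both fronts start instead from the face of degree one. Adding the two bounds finishes the proof.
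\end{proof}

\subsection{Removing leaves}

A set $S$ of at least two leaves spans a labelled tree $\tau_S$. Each edge of $\tau_S$ is a path of $\tau$, and inherits the bottom, label and sign of the lowest edge on that path. An edge of $\tau$ is \emph{kept} if it is also an edge of $\tau_S$. For each edge there are at most three leaves whose presence in $S$ ensures that it is kept.

\begin{lemma}\label{l:persist}
\begin{enumerate}[label=(\roman*)]
\item To each edge $a$ of $\widehat\Delta(\tau)$ one can associate a set $I(a)$ of edges of $\tau$, containing those that index its incident faces, such that $\widehat\Delta(\tau_S)$ shares $a$ whenever all of $I(a)$ is kept. Moreover $\sum_a|I(a)|\le Cn$, and $|I(a)|\le CH$ for $a$ in $\Delta(\tau)$.
\item If no edge between the roots of $\tau$ and $\tau_S$ is terminal, then every face of $\Delta(\tau_S)$ is a face of $\Delta(\tau)$.
\end{enumerate}
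\end{lemma}

\begin{proof}
(i) For a side $\sigma$, list the edges on which a gap of $\sigma$ ends at some time in its life. This list includes the edge whose face created $\sigma$. Add the edge whose triangle has base $\sigma$, if there is one. Let $I(\sigma)$ consist of the listed edges and, for each non-terminal one, a descendant with a smaller label. Let $I(a)$ be the union of $I(\sigma)$ over the one or two sides that form $a$.

Apart from the edges that trim $\sigma$, at most four edges are listed. The bounds on the sizes follow from the description of the life of a side.

Suppose that $I(\sigma)$ is kept. Each listed edge is terminal in $\tau_S$ if and only if it is terminal in $\tau$, and it has the same sign. A gap of $\sigma$ at level $r$ joins two points of kept edges and has labels larger than $r$ in between. It therefore induces a gap of $\tau_S$ with the same ends, and each end is still a foot, or still a stem.

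It follows that the same rule creates $\sigma$ in both sweeps, in the same position on the same face. Here (R1) and (R2) cannot be confused, since the new side joins a foot to itself in (R1) and two distinct feet in (R2). From then on, the next event that affects $\sigma$ is given by the lowest bottom visited inside its gaps, or by a node if there is no such bottom. That bottom belongs to a listed edge, so the same event occurs in $\tau_S$. By induction $\sigma$ has the same life in both sweeps, and receives the same length.

(ii) Let $e\in\tau_S^\circ$, and let $b$ be a strict ancestor in $\tau$ of the edge that carries the bottom of $e$. We must check that $b$ is not terminal. If $b$ lies on $e$, the bottom of $e$ provides a lower descendant. If $b$ lies on a strict ancestor $e'$ of $e$, then $e'$ has a descendant with label smaller than $m(e')\le m(b)$. The remaining case is covered by the assumption.
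\end{proof}

\section{The Brownian sphere and uniform triangulations}\label{s:recall}

\subsection{Definitions}

Write $Z_s$ for the value of $Z$ at $\pr(s)$. Identify $0$ with $1$, and let $[s,t]$ denote the cyclic interval from $s$ to $t$. Set
\[
D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\Big).
\]
For $\eta\ge0$, let
\[
D_\eta(s,t)=\inf\sum_{i=1}^k\big(D^\circ(s_i,t_i)+\eta\big),
\]
where the infimum is over $k\ge1$ and over chains with $s_1=s$, $t_k=t$ and $\pr(t_i)=\pr(s_{i+1})$. Then $D=D_0$ is a pseudo-distance, and $D_\eta\downarrow D$ as $\eta\downarrow0$. The Brownian sphere is $\cS=[0,1]/\{D=0\}$, and $\mu$ is the image of Lebesgue measure. Let $\rho\in\cS$ be the point where $Z$ is minimal.

\subsection{Known properties}

\begin{enumerate}[label=(F\arabic*)]
\item\label{f:marg} The plane subtree of $\cT$ spanned by the root and $n$ uniform points has a uniform binary shape. Independently, its $2n-1$ edge lengths have density proportional to $Le^{-2L^2}$, where $L$ is their sum \cite{Al,LG05}.

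\item\label{f:hold} For every $\alpha\in(0,1)$, the H\"older constant of $Z$ for the exponent $1/(4+\alpha)$ has moments of all orders, by Kolmogorov's criterion. So does $\sup_{x,r}\mu(B(x,r))/r^{4-\alpha}$ \cite[Corollary 6.2]{LG10}.

\item\label{f:geo} The space $\cS$ is geodesic. If $D(s,t)=0$, then $D^\circ(s',t')=0$ for some $s',t'$ with $\pr(s')=\pr(s)$ and $\pr(t')=\pr(t)$ \cite[Theorem 3.4]{LG07}. If $x$ lies on a geodesic from $\rho$ to $y$, then $D(x,y)=D^\circ(s,t)$ for some preimages $s,t$ of $x,y$. Finally, $D(U_1,U_2)$ has the law of $D(\rho,U_1)=Z_{U_1}-\min Z$ \cite{LG10,LG13,Mi}.

\item\label{f:mie} Let $\gamma$ be the almost surely unique geodesic between the images of $U_1$ and $U_2$. Let $\Gamma$ be the set of $y\in\gamma$ such that every geodesic from $y$ to $\rho$ meets $\gamma$ only at $y$. A subarc of $\gamma$ whose interior avoids $\Gamma$ is the concatenation of at most two pieces of geodesics to $\rho$ \cite[Section 2.3]{Mi}.

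There is $\beta\in(0,1)$ such that, with probability at least $1-C\varepsilon^\beta$, the set $\Gamma$ is covered by $\varepsilon^{\beta-1}$ balls of radius $\varepsilon$. This is the first moment estimate of \cite[Section 4]{Mi}, from which the almost sure covering property of \cite[Section 2.3]{Mi} is deduced.

\item\label{f:root} Let $V\ge3$. Remove from a map of $\bT_V$ the face of degree one and the adjacent triangle, and glue the two other sides of that triangle. This is a bijection onto the rooted triangulations of the sphere with $V$ vertices \cite[Section 2.1]{CL}.

A critical Boltzmann triangulation of the $1$-gon has $V$ vertices with probability of order $V^{-5/2}$, and its root degree has an exponential tail \cite[Proposition 30]{CL}. By re-rooting and a union bound, the largest degree in a uniform element of $\bT_V$ exceeds $k$ with probability at most $CV^{7/2}e^{-ck}$.

\item\label{f:eden} Give independent $\mathrm{Exp}(1)$ lengths to the edges of a uniform rooted triangulation with $V$ vertices. Let $d$ be the resulting distance between faces, and $d_{\rm gr}$ the graph distance. Then $V^{-1/4}\max|d(f,g)-2\sqrt3\,d_{\rm gr}(v,w)|\to0$ in probability, the maximum being over faces $f,g$ and vertices $v,w$ incident to them \cite{CL}.
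\end{enumerate}

\section{Distributions on labelled trees}\label{s:law}

Let $M$ be the following measure on labelled trees. The shape is chosen under the counting measure, and the signs are independent and fair. The differences $z(u)-m(e)$, over all pairs with $u$ a node at an end of $e$, are independent $\mathrm{Exp}(1)$ variables. The labels thus have density $e^{-|\tau|}$, where $|\tau|$ is the sum of these differences. Trees with $n$ leaves have total mass $\Cat_{n-1}$, the Catalan number, and we let $P_n$ be the corresponding probability measure.

\subsection{The law of the triangulation}

\begin{proposition}\label{p:bij}
Restrict $M$ to reduced trees with $V\ge2$ leaves. Its image under $\Delta$ is
\[
(V-1)\,6^{2-V}\sum_{T\in\bT_V}\delta_T\otimes\prod_{a\in T}e^{-\ell(a)}\,\mathrm d\ell(a).
\]
\end{proposition}

\begin{proof}
Fix $T\in\bT_V$ and generic lengths $\ell$. The map $T$ has $2V-2$ faces and $3V-4$ edges. We list the reduced trees that produce $(T,\ell)$, and then compute a Jacobian. Normalise the smallest label to be $0$, and think of $r$ as time.

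\emph{Replaying the sweep.} During the sweep, an edge of $T$ burns at a speed equal to the number of gaps that represent it. It is used as a base, or closed, exactly when its whole length has burnt. The map $T$ then says which case of Tutte's decomposition occurs. We can therefore replay the sweep from $(T,\ell)$ if we also know:
\begin{enumerate}[label=(\alph*)]
\item the edge $a_0$ that is closed at the root of the tree;
\item which of the two sides of $a_0$ corresponds to the corner between the left and right children of the root;
\item each time the base is a double side, which of its two gaps is $G$.
\end{enumerate}
Indeed, these data locate all the stems. In (R2), the stem stays where it is if the base is simple, and otherwise goes to the new side prescribed by (c). In (R3), we must know which of the two polygons belongs to the cluster closer to the root. If there is no stem, it is the one containing $a_0$. If there is a stem and the base is simple, it is the one containing the double side. If the base is double, it is prescribed by (c). The other polygon receives a stem on its new side, and its position to the left or right of the triangle determines the sign.

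Conversely, run this replay with arbitrary data (a)--(c), and suppose that $a_0$ ends up being closed rather than used as a base. Read the events backwards. A closing creates a node, from which two feet, and a stem if there is a double side, grow downwards at unit speed. A new vertex ends the corresponding foot in a leaf. A split joins the stem of one cluster to the corresponding foot of the other. The last foot ends at time $0$. This builds a unique labelled tree, whose sweep is the given replay. The tree is reduced: when an inner edge is formed, the cluster descending from it has a foot, which continues to a lower level.

\emph{The admissible edges $a_0$.} The polygon containing $a_0$ has only simple sides. Any dual path from the face of degree one to a face inside this polygon crosses one of these sides. By induction, as in Dijkstra's algorithm, each triangle glued in this polygon appears at a time equal to its distance from the face of degree one. So $a_0$ is used as a base if and only if it belongs to the tree of shortest dual paths from that face. There are thus
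\[
(3V-4)-(2V-3)=V-1
\]
admissible edges $a_0$, whatever the choices (b) and (c).

\emph{The Jacobian.} The $3V-4$ positive labels are the times of the events after the first one. Each of these events completes one edge of $T$. The length of that edge is its final speed times the time of the event, minus a linear combination of earlier times. The change of variables from labels to lengths is therefore triangular.

The final speed is $1$ for a simple base and $2$ for a double base. It is $2$ for the closing at the root, and $3$ for each of the other $V-2$ closings. If $k$ choices (c) are made, the Jacobian is $2^k\cdot2\cdot3^{V-2}$. The sum of $2^{-k}$ over all possible sequences of choices (c) is one, and the two choices (b) cancel the next factor. The signs of the $V-2$ inner edges are prescribed, which contributes $2^{2-V}$. The signs of leaf edges are irrelevant.

Finally, $|\tau|$ is the integral over $r>0$ of the number of boundary points of clusters, which is the number of gaps. In a reduced tree each of these gaps represents a side. Hence $|\tau|=\sum_a\ell(a)$, and the formula follows.
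\end{proof}

A labelled tree is obtained from its pruned tree by attaching, at each leaf, a possibly empty tree with larger labels. Let $t_k$ be the total weight of the attachments that give $k$ leaves, with $t_1=1$. The measure $M$ factorises over this decomposition. Write $k_1,\dots,k_V$ for the numbers of leaves given by the attachments, from left to right. Under $P_n$ and conditionally on $V$, we deduce that
\begin{equation}\label{e:fact}
\begin{gathered}
\Delta(\tau)\text{ is uniform on }\bT_V\text{, with independent }\mathrm{Exp}(1)\text{ lengths},\\
(k_1,\dots,k_V)\text{ is exchangeable and independent of }\tau^\circ.
\end{gathered}
\end{equation}

\subsection{The number of vertices}

\begin{proposition}\label{p:size}
We have $t_k=O(4^kk^{-5/2})$. Under $P_n$, the variable $V$ has mean $\frac23(n+1)$ and variance $O(n^{3/2})$, and $\sum_ik_i^2$ has mean $O(n^{3/2})$.
\end{proposition}

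\begin{proof}
For $0<x\le\frac14$, set $q=\sqrt{1-4x}$ and
\[
B=\sum_{k\ge1}\Cat_{k-1}x^k=\frac{1-q}2,\qquad t=\sum_{k\ge1}t_kx^k.
\]
A \emph{planted} tree consists of one edge and its descendants. Let $w(y)$ be the total weight of the planted trees issued from a node with label $y\ge0$ whose labels are all positive, with a factor $x$ per leaf. Decomposing along the first edge gives
\begin{equation}\label{e:w}
w(y)=\int_0^ye^{m-y}g(m)\,\mathrm dm,\qquad g(m)=x+\int_0^\infty e^{-h}w(m+h)^2\,\mathrm dh.
\end{equation}
Thus $w'=g-w$ and $g'=g-x-w^2$, so that $w''=w-x-w^2$. We have $w(0)=0$ and $w'(0)=g(0)=t$. At infinity, $w\to B$ and $w'\to0$. Since $w'^2-w^2+2xw+\frac23w^3$ is constant and $x=B-B^2$,
\begin{equation}\label{e:t}
t^2=B^2-\tfrac43B^3=\frac{(1-q)^2(1+2q)}{12}=\frac{1-3q^2+2q^3}{12}.
\end{equation}
The function $t$ is analytic off $[\frac14,\infty)$, and its expansion in $q$ has no linear term. Singularity analysis gives the bound on $t_k$.

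Let $X_V$ be the mass of the reduced trees with $V$ leaves. The factorisation of $M$ gives $\sum_VX_Vt^V=B^2$. The series $\sum_n\Cat_{n-1}\E[V^j]x^n$ is obtained from this one by applying $j$ times the operator $t\frac{\mathrm d}{\mathrm dt}$, which equals $\frac{t^2}B\frac{\mathrm d}{\mathrm dx}$ by \eqref{e:t}. For $j=1$ and $j=2$ we find
\[
\frac1{6q}-\frac q2+\frac{q^2}3\qquad\text{and}\qquad\frac{1+q-2q^2}6\Big(\frac1{3q^3}+\frac1q-\frac43\Big).
\]
The coefficients of $x^n$ in $-q/2$, $q^{-1}$ and $q^{-3}$ are $\Cat_{n-1}$ times $1$, $2(2n-1)$ and $2(4n^2-1)$ respectively. Hence $\E[V]=\frac23(n+1)$ and $\E[V^2]=\frac49n^2+O(n^{3/2})$.

The expected number of terminal edges leading to $k<n$ leaves is $(n-k+1)\Cat_{n-k}\,t_k/\Cat_{n-1}$. Therefore
\[
\E\Big[\sum_ik_i^2\Big]\le Cn^{3/2}\sum_{k<n}k^{-1/2}(n-k)^{-1/2}=O(n^{3/2}).\qedhere
\]
\end{proof}

\begin{remark}
Lagrange inversion in \eqref{e:t} gives $X_V=\frac2V[y^{V-2}](1-\frac43y)^{-V/2}$. Proposition~\ref{p:bij} then yields $|\bT_V|=1,4,32,336$ for $V=2,3,4,5$, in agreement with the classical enumeration \cite[Section 2.1]{CL}.
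\end{remark}

\subsection{The sampled tree}

\begin{proposition}\label{p:sample}
On an enlarged probability space there are random variables $\lambda_n>0$ such that $\tau_n$, with its labels multiplied by $\lambda_n$, has law $P_n$. With $\kappa_n=2(2n)^{1/4}$, we have $|\lambda_n/\kappa_n-1|\le n^{-1/3}$ w.o.p.
\end{proposition}

\begin{proof}
Let $L_n$ be the total length of $\tau_n$ in $\cT$. Integrate out the root edge in \ref{f:marg}. We find that the $2n-2$ lengths of $\tau_n$, divided by $L_n$, are uniform on the simplex and independent of the shape.

Let $G_n$ be an independent $\mathrm{Gamma}(2n-2)$ variable, and set $\lambda_n^2=2G_n/L_n$. Then $\lambda_nZ$ is a Brownian motion along edges whose durations are independent and exponential with rate $\frac12$. For Brownian motion stopped at such a time, the fall to the minimum and the subsequent rise are independent $\mathrm{Exp}(1)$ variables, by the Wiener--Hopf factorisation. This gives the law $P_n$.

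In \ref{f:marg}, the variable $2L^2$ has law $\mathrm{Gamma}(n)$, and $0\le L-L_n\le\max\mathbf e$. The last claim follows from the concentration of Gamma variables.
\end{proof}

Together with \eqref{e:fact} and Proposition~\ref{p:size}, this proves Theorem~\ref{t:law}, except for the almost sure convergence of $V_n/n$, which is proved next.

\section{Application to the growing triangulations}\label{s:app}

\subsection{One step of the algorithm}

\begin{proof}[Proof of Theorem~\ref{t:local}]
By exchangeability, $\tau_n$ is obtained from $\tau_{n+1}$ by removing a uniform leaf. Let $E_n$ be the event that this leaf is a child of the root and that the other edge at the root is terminal. Then
\[
\P(E_n)=\frac{2t_n}{(n+1)\Cat_n}=O(n^{-2}).
\]
Off $E_n$, every face of $\Delta_n$ is a face of $\Delta_{n+1}$, by Lemma~\ref{l:persist}(ii). The Borel--Cantelli lemma gives the second assertion.

The event $E_n$ contributes $O(1/n)$ to the expected number of unshared edges. Off $E_n$, the map $\Delta_n$ has no more edges than $\Delta_{n+1}$, so it is enough to count the unshared edges of $\Delta_{n+1}$. Such an edge is either incident to one of the $2(V_{n+1}-V_n)$ new faces, or not shared with $\widehat\Delta(\tau_n)$. The first kind has bounded expected number, because $\E[V_{n+1}-V_n]=\frac23$ and $n\P(E_n)$ is bounded. By Lemma~\ref{l:persist}(i), the second kind has conditional expected number at most $\sum_a3|I(a)|/(n+1)\le C$ given $\tau_{n+1}$.
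\end{proof}

By Proposition~\ref{p:size} and Chebyshev's inequality, $V_n/n\to\frac23$ almost surely along $n=j^3$. Since $V_n$ is eventually non-decreasing, the whole sequence converges. This completes the proof of Theorem~\ref{t:law}.

\subsection{Upper bounds on distances}

The times $U_1,\dots,U_n$ cut the circle $[0,1]$ into $n$ \emph{spacings}. The leaves of $\tau_n$ cut its contour into $n$ corresponding arcs. The path of $\cT$ between two consecutive leaves is contained in the image of their spacing, so all labels on an arc are values taken by $Z$ on that spacing. Let $\omega_n$ be the largest oscillation of $Z$ on a spacing. By \ref{f:hold}, for every $\delta>0$ we have $\omega_n\le n^{-1/4+\delta}$ w.o.p.

If $s$ lies in the half-open spacing starting at $U_i$, let $F_n(s)=\bar f(e)$, where $e$ is the edge leading to the leaf $\pr(U_i)$. We write $d_n(s,t)=d_n(F_n(s),F_n(t))$. For each edge $e$, let $s_e$ be the last time whose image under $\pr$ is the bottom of $e$. Thus $x_{f(e)}$ is the image of $s_e$ in $\cS$.

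\begin{lemma}\label{l:good}
Fix $\delta\in(0,\frac14)$ and set $\eta_n=n^{-1/4+\delta}$. The following event $\Omega_n$ holds w.o.p.
\begin{enumerate}[label=(\roman*)]
\item If $\pr(s)$ is an interior point of an edge $e$ of $\tau_n$, then $d_n(\bar f(e),F_n(s))\le\eta_n$.
\item For all $s,t$, we have $d_n(s,t)\le D_{\eta_n}(s,t)$.
\item If $f(e)$ and $f(e')$ are adjacent in $\Delta_n$, then $D_{\eta_n}(s_e,s_{e'})\le C\eta_n$.
\item All degrees in $\Delta_n$ are at most $n^\delta$. A self-avoiding dual path of length $L$ crosses at most $(L+1)n^{1/4+\delta}$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $P_n$, each of $A$, $H$ and $K$ is w.o.p. smaller than any fixed positive power of $n$. For $A$ and $H$ this follows from \eqref{e:fact} and \ref{f:root}. For $K$ it is Lemma~\ref{l:stems} in the appendix.

Put $\xi_n=n^{-1/4+\delta/2}$. By Lemma~\ref{l:dist} and Proposition~\ref{p:sample}, the following holds w.o.p. If the arcs of the spacings containing $s$ and $t$ run along the edges $e$ and $e'$ respectively, then
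\begin{equation}\label{e:arc}
d_n(\bar f(e),\bar f(e'))\le D^\circ(s,t)+\xi_n.
\end{equation}
Indeed, replacing labels by values of $Z$ costs at most $4\omega_n$. Taking $s=t$ gives (i).

Suppose that $\pr(s)=\pr(t)$ and that $s,t$ lie in different spacings. This point separates the sampled leaves in $(s,t)$ from the others. Both arcs therefore pass through it, and so they run along a common edge. By \eqref{e:arc}, $d_n(s,t)\le2\xi_n$. Applying this bound and \eqref{e:arc} along a chain gives (ii).

For (iii), let $a$ be the edge between the two faces, and let $\sigma$ be a side forming $a$, created by $f(e)$ say. Its life ends at a point $y$ of $\tau_n$ whose label is at most $m(e)+\ell(a)$. This point is either the bottom of $e'$ or the node at which $a$ is closed. When $\sigma$ is created, one of its gaps ends on $e$. The point $y$ is visited by this gap or, if $\sigma$ is double, by its other gap. In the latter case the two gaps end on the same stem.

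All labels in these gaps are at least $m(e)$. Moving along a gap between two of the points just mentioned thus costs at most $2\ell(a)+4\omega_n$ for $D^\circ$. Passing from one side of an edge of $\tau_n$ to the other costs one step of a chain and at most $4\omega_n$. We reach $y$ from $s_e$ in a bounded number of such moves. If $a$ is closed at $y$, we do the same from $s_{e'}$. Since all lengths are at most $\xi_n$ w.o.p., (iii) follows.

For (iv), there are at most $Cn2^k$ self-avoiding dual paths with $k$ edges. A sum of $k$ independent $\mathrm{Exp}(1)$ variables is smaller than $k/10$ with probability at most $(e/10)^k$. By \eqref{e:fact} and a union bound, w.o.p. every such path satisfies $k\le n^\delta+10\lambda_nL$.
\end{proof}

\subsection{A lower bound at a fixed time}

Let $\psi(x)=1-e^{-x}$.

\begin{proposition}\label{p:fixed}
There is $c_0>0$ such that $\E\big|\psi(d_n(U_1,U_2))-\psi(D(U_1,U_2))\big|\le Cn^{-c_0}$.
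\end{proposition}

\begin{proof}
By Lemma~\ref{l:good}(ii) and Lemma~\ref{l:toll} in the appendix, the positive part of the difference has mean $O(n^{-c})$. It is therefore enough to prove that
\begin{equation}\label{e:mean}
\E[\psi(d_n(U_1,U_2))]\ge\E[\psi(D(U_1,U_2))]-Cn^{-c}.
\end{equation}
Write $\approx$ for equality up to $O(n^{-c})$. Let $f_0$ be the face of degree one, and let $f_1,f_2$ be independent uniform faces of $\Delta_n$.

\emph{From sampled points to uniform faces.} By Proposition~\ref{p:size}, outside an event of probability $O(n^{-1/2})$, we have $V_n\ge n/2$ and the first two points lie in different attachments. By \eqref{e:fact}, the leaves of $\tau_n^\circ$ that index $F_n(U_1)$ and $F_n(U_2)$ can thus be coupled with two independent uniform leaves of $\tau_n^\circ$, with failure probability $O(n^{-1/2})$.

For an edge $e$ of $\tau_n^\circ$ issued from the node $u$, let $\hat e$ be the last leaf edge of $\tau_n^\circ$ in the left subtree of $u$. The map $e\mapsto\hat e$ is two-to-one onto all leaf edges but one. A single arc of the contour of $\tau_n$ runs along both $e$ and $\hat e$. By \eqref{e:arc}, w.o.p.
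\begin{equation}\label{e:hat}
d_n(f(e),f(\hat e))\le\xi_n\qquad\text{and}\qquad D(x_{f(e)},x_{f(\hat e)})\le2\omega_n
\end{equation}
for all such $e$. It follows that
\[
\E[\psi(d_n(U_1,U_2))]\approx\E[\psi(d_n(f_1,f_2))],\qquad
\E[\psi(d_n(f_0,F_n(U_1)))]\approx\E[\psi(d_n(f_0,f_1))].
\]

\emph{Re-rooting.} Since $x\psi'(x)$ is bounded, we may replace $d_n$ by $\lambda_nd_n/\kappa_n$ on the right-hand sides. The lengths are then independent and identically distributed. Apply the bijection of \ref{f:root}, giving the glued edge the length of its left side. This changes distances by at most the largest length, and $f_0$ is within twice that length of the root face. The law of the resulting weighted triangulation is invariant under uniform re-rooting. Hence
\[
\E[\psi(d_n(f_1,f_2))]\approx\E[\psi(d_n(f_0,f_1))].
\]

\emph{Distance to the root.} The attachment containing the first point has $O(n^{1/2})$ leaves on average. So it has at most $n^{3/4}$ leaves with probability $1-O(n^{-1/4})$. By \ref{f:hold}, w.o.p. the oscillation of $Z$ over any $n^{3/4}+1$ consecutive spacings is at most $n^{-1/20}$. Also, the smallest label of $\tau_n$ is at most $\min Z+\omega_n$. The lower bound of Lemma~\ref{l:dist} now gives
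\[
d_n(f_0,F_n(U_1))\ge Z_{U_1}-\min Z-2n^{-1/20}
\]
with probability $1-O(n^{-1/4})$. With \ref{f:geo}, this proves \eqref{e:mean}.
\end{proof}

\subsection{Almost sure convergence}

\begin{proposition}\label{p:as}
Almost surely, $d_n(U_1,U_2)\to D(U_1,U_2)$.
\end{proposition}

\begin{proof}
Write $Y_n=d_n(U_1,U_2)$ and $Y=D(U_1,U_2)$. Fix an integer $N>\max(1,1/c_0)$, and take $\delta=1/(4N)$ in Lemma~\ref{l:good}. Almost surely $\Omega_n$ holds for all large $n$, so $\limsup Y_n\le Y$ by part (ii) of that lemma.

For the lower bound, fix $\varepsilon,L>0$ and set
\[
B_n=\Omega_n\cap\{Y_n<Y-2\varepsilon,\ Y\le L\}.
\]
Let $m=j^N$ and $m'=(j+1)^N$. We claim that, for $j$ large,
\begin{equation}\label{e:max}
\P\Big(\bigcup_{m\le n<m'}B_n\Big)\le2\,\P(Y_m<Y-\varepsilon,\ Y\le L)+2\,\P(\Omega_m^c).
\end{equation}
By Proposition~\ref{p:fixed}, the right-hand side is $O(j^{-Nc_0})$. The proposition then follows from the Borel--Cantelli lemma.

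Let $\mathcal G_n$ be generated by $(\mathbf e,Z)$, the signs, $U_1$, $U_2$, the unordered set $\{U_3,\dots,U_n\}$ and $(U_i)_{i>n}$. The event that $n$ is the \emph{last} index in $[m,m')$ for which $B_n$ occurs belongs to $\mathcal G_n$. We work on this event, conditionally on $\mathcal G_n$. Then $\tau_m$ is spanned by a uniform set of $m$ leaves of $\tau_n$ containing the first two. Each leaf is omitted with probability at most $Cn^{-1/N}$.

Take a shortest dual path from $F_n(U_1)$ to $F_n(U_2)$. It crosses at most $(L+1)n^{1/4+\delta}$ edges. Call such an edge $a$ \emph{broken} if some element of $I(a)$ is not kept. By Lemma~\ref{l:persist}, this has probability at most $Cn^{\delta-1/N}$. The number $W$ of broken edges thus satisfies
\begin{equation}\label{e:broken}
\E[\eta_mW\mid\mathcal G_n]\le C(L+1)\,n^{3\delta-1/N}\longrightarrow0.
\end{equation}
Moreover $\tau_m$ and $\tau_n$ have the same root with conditional probability $1-O(n^{-1/N})$. Suppose that they do, and that $\Omega_m$ holds.

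We send each face $f(e)$ of the path to a face $\Phi(e)$ of $\Delta_m$. If $e$ is kept, $\Phi(e)$ is $\bar f(e)$ computed in $\tau_m$. Otherwise it is $F_m(s_e)$. In both cases $\Phi(e)$ is within $\eta_m$ of $F_m(s_e)$. Consider an edge $a$ of the path, between $f(e)$ and $f(e')$.
\begin{itemize}
\item If $a$ is not broken, it is shared with $\widehat\Delta(\tau_m)$. Either it is an edge of $\Delta_m$, or it lies in another component and $\Phi(e)=\Phi(e')$. So $d_m(\Phi(e),\Phi(e'))\le\ell(a)$.
\item If $a$ is broken, we use Lemma~\ref{l:good}(ii) at time $m$ and (iii) at time $n$. Since $D_{\eta_m}\le(\eta_m/\eta_n)D_{\eta_n}$, we get $d_m(\Phi(e),\Phi(e'))\le C\eta_m$.
\end{itemize}
It remains to treat the ends of the path. We have $F_n(U_1)=f(b)$ for a terminal edge $b$ leading to the first point. The edge $b'$ of $\tau_m$ that contains $b$ is terminal too, so $F_m(U_1)=\bar f(b')$. By Lemma~\ref{l:good}(i), this face is within $2\eta_m$ of $\Phi(b)$. The same holds for $U_2$. Altogether,
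\[
Y_m\le Y_n+C\eta_m(W+1).
\]
By \eqref{e:broken}, for $j$ large there is conditional probability at least $\frac12$ that the roots agree and the last term is at most $\varepsilon$. In that case, either $\Omega_m$ fails or $Y_m<Y-\varepsilon$. Summing over the last index $n$ proves \eqref{e:max}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conv}]
\emph{Distances.} By exchangeability, almost surely $d_n(U_i,U_k)\to D(U_i,U_k)$ for all $i,k$. The $U_i$ are dense, $D^\circ$ is continuous and vanishes on the diagonal, and we have $D\le D^\circ$ and eventually $d_n\le D^\circ+\eta_n$. Hence $d_n\to D$ uniformly on $[0,1]^2$. Each face $f(e)$ is eventually within $\eta_n$ of $F_n(s_e)$, and \eqref{e:main} follows.

\emph{Measures.} Fix $\theta\in(0,1)$ and let $i=\lceil\theta V_n\rceil$. By \eqref{e:fact} and the variance formula for sampling without replacement,
\[
\E\Big[\Big(\frac{k_1+\dots+k_i}n-\frac i{V_n}\Big)^2\Big]\le\frac1{n^2}\,\E\Big[\sum_lk_l^2\Big]=O(n^{-1/2}).
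\]
If $e$ is the $i$-th leaf edge of $\tau_n^\circ$, then $s_e$ lies in the spacing that follows the sampled time of rank $k_1+\dots+k_i$. So $s_e\to\theta$ almost surely along $n=j^3$. Apply this to all rational $\theta$. Along that subsequence, the empirical measure of the times $s_e$, over the leaf edges of $\tau_n^\circ$, converges to Lebesgue measure.

By \eqref{e:hat}, the empirical measure of the positions of all faces converges to $\mu$ along the same subsequence. The sets of faces are eventually increasing and have size $2V_n-2\sim4n/3$. The convergence therefore holds along all integers. With \eqref{e:main}, it implies Gromov--Hausdorff--Prokhorov convergence.

\emph{Graph distance.} Place each vertex at the position of the face that created it. These faces are indexed by the leaf edges of $\tau_n^\circ$, so the empirical measure of the vertices converges to $\mu$ by \eqref{e:hat}. By \eqref{e:fact} and \ref{f:root}, we may apply \ref{f:eden} to the distance $\lambda_nd_n$, conditionally on $V_n$. Since $\kappa_n/(2\sqrt3)=(2n/9)^{1/4}$, the last assertion follows from \eqref{e:main}.
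\end{proof}

\appendix
\section{Two technical estimates}

\subsection{The number of stems}

\begin{lemma}\label{l:stems}
For all $n$ and $k$, we have $P_n(K>k)\le Cn^{5/2}e^{-ck}$.
\end{lemma}

\begin{proof}
Consider the Galton--Watson tree in which the root is a node and every other vertex is a node with probability $\frac12$, labelled as under $M$. It has $n$ leaves with probability of order $n^{-3/2}$, and its conditional law is then $P_n$.

Fix a node $u$ and a direction along the contour. Let $b_1,b_2,\dots$ be the edges from $u$ towards the root. The contour meets them in this order, and between them it explores the subtrees that hang on the chosen side. Call $b_i$ a \emph{record} if its label is smaller than all labels on the preceding edges and subtrees.

Let $v$ be a visit of the bottom of an edge issued from $u$. If a gap containing $v$ ends, in the chosen direction, on a stem, then this stem lies on a record. It is therefore enough to bound the number of records.

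The expected number of nodes at each height is one. By the many-to-one formula, we may consider an infinite line $b_1,b_2,\dots$ along which the label alternately falls and rises by independent $\mathrm{Exp}(1)$ amounts. At each node of this line, an independent planted Galton--Watson tree hangs on the chosen side with probability $\frac12$. After a record, the rest of the line, seen from its label, is independent of the past and has a fixed law. So the number of records either has a geometric tail or is almost surely infinite. In the first case, a union bound over the heights below $n$ proves the lemma.

We exclude the second case. Let $\phi(y)$ be the probability that a planted tree issued from label $y$ has a negative label. Then $\phi=1-2w$, where $w$ is given by \eqref{e:w} with $x=\frac14$. Thus $\phi''=\phi^2/2$, $\phi(0)=1$ and $\phi(\infty)=0$, which gives
\[
\phi(y)=\frac{12}{(y+\sqrt{12})^2}.
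\]
Let $\chi(y)$ be the probability that the first bottom met with label below $z(u)-y$ lies on the line. Decomposing along $b_1$ shows that $\chi$ is the smallest non-negative solution of
\[
\chi(y)=e^{-y}+\int_0^ye^{m-y}\int_0^\infty e^{-h}\Big(1-\frac{\phi(m+h)}2\Big)\chi(m+h)\,\mathrm dh\,\mathrm dm.
\]
By \eqref{e:w}, the function $\phi$ solves the same equation, so $\chi\le\phi$. Each record lowers the current minimum by a positive amount, and the sum of these amounts has mean $\int_0^\infty\chi\le\sqrt{12}$. If there were almost surely infinitely many records, the amounts after the first would be independent and identically distributed, and their sum would be infinite.
\end{proof}

\subsection{Chains with a cost per step}

\begin{lemma}\label{l:toll}
There is $c>0$ such that $\P\big(D_\eta(U_1,U_2)>D(U_1,U_2)+C\eta^c\big)\le C\eta^c$ for all $\eta\in(0,1)$.
\end{lemma}

\begin{proof}
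For $x,y\in\cS$, let $D_\eta(x,y)$ be the supremum of $D_\eta(s,t)$ over their preimages. This function satisfies the triangle inequality. By \ref{f:geo}, two preimages $s,s'$ of one point satisfy $D_\eta(s,s')\le3\eta$. Hence
\begin{equation}\label{e:pre}
D_\eta(x,y)\le D^\circ(s,t)+7\eta
\end{equation}
for any preimages $s,t$ of $x,y$.

Take $\beta$ from \ref{f:mie} and let $\alpha=\beta/4$. Cut $[0,1]$ into $\lceil\eta^{-4-2\alpha}\rceil$ closed intervals of equal length. By \ref{f:hold}, with probability $1-O(\eta)$, the oscillation of $Z$ on each interval is at most $\eta$, and every ball of radius $4\eta$ has mass at most $\eta^{4-\alpha}$. We work on this event.

Consider a geodesic of length at most $\eta$, from $x$ to $y$. Any interval whose image meets it has its image in $B(x,4\eta)$. So there are at most $C\eta^{-3\alpha}$ such intervals. Their images are closed and cover a connected set. We can therefore go from $x$ to $y$ through a sequence of distinct intervals whose consecutive images intersect. By \eqref{e:pre},
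\begin{equation}\label{e:rough}
D_\eta(x,y)\le C\eta^{1-3\alpha}.
\end{equation}

Now cut $\gamma$ into consecutive pieces of length $\eta$, the last one being possibly shorter. By \ref{f:mie}, with probability $1-O(\eta^\beta)$, at most $C\eta^{\beta-1}$ pieces meet $\Gamma$. We apply \eqref{e:rough} to each of them. The rest of $\gamma$ consists of at most $C\eta^{\beta-1}$ pieces of geodesics to $\rho$. By \ref{f:geo} and \eqref{e:pre}, each of these costs at most its length plus $7\eta$. Summing gives
\[
D_\eta(U_1,U_2)\le D(U_1,U_2)+C\eta^{\beta-3\alpha},
\]
and $\beta-3\alpha=\beta/4$.
\end{proof}

\end{document}
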